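\documentclass[10pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{The $2n$-th moment of $L$-functions on $\GL(n)$ in the spectral aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lindel\"of hypothesis on average for the $2n$-th moment of standard $L$-functions on $\GL(n)$, and for the second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions, over cusp forms of level one ordered by spectral parameter. For $n=3$ this settles the sixth moment bound. Both bounds persist in subfamilies so thin that a single term recovers the convexity bound.
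\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moments in the spectral aspect}

A moment bound of Lindel\"of strength says that the $L$-functions in a family are on average as small as the Lindel\"of hypothesis predicts. The higher the moment, the more it says about single members. Let $\mathcal F(T)$ be the set of cuspidal automorphic representations $\pi$ of $\mathrm{PGL}(n)$ over $\Q$ that are unramified at all primes and whose infinitesimal character $\mu_\pi\in\C^n$ satisfies $\|\mu_\pi\|\leq T$. By Weyl's law \cite{Mu}, the Hecke--Maa{\ss} forms for $\mathrm{SL}_n(\Z)$ account for $\asymp T^d$ of them, where
$$d=\frac{n(n+1)}{2}-1,$$
and one expects for every $k$ that
\begin{equation}\label{lindelof}
\sum_{\pi\in\mathcal F(T)}|L(1/2,\pi)|^{2k}\ll T^{d+\eps}.
\end{equation}

For $n=2$ the fourth moment follows from the spectral large sieve \cite{DI}. For $n=3$, Blomer and Buttcane \cite{BB1} treated the fourth moment, even in short windows, with the Kuznetsov formula. The sixth moment is known in the level aspect \cite{BBM}. In the spectral aspect it involves Dirichlet polynomials of length $T^{9/2}$ in a family of size $T^5$, and at this length the large sieve inequalities of \cite{BB2, Yo} lose a power of $T$. In general rank, the moment behind Nelson's subconvexity theorem \cite{Ne} has order $2n-2$. We reach the next even moment in every rank.

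\begin{thm}\label{thm1}
Let $n\geq 3$, $T\geq 1$ and $|t|\leq T$. Then
$$\sum_{\pi\in\mathcal F(T)}|L(1/2+it,\pi)|^{2n}\ll_{n,\eps}T^{d+\eps}.$$
\end{thm}

In particular, the sixth moment for $\mathrm{SL}_3(\Z)$ is $O(T^{5+\eps})$. Among the even moments, $2n$ is the last one that does not imply subconvexity: \eqref{lindelof} with $k=n+1$ would give $L(1/2,\pi)\ll T^{n/4-1/(2n+2)+\eps}$. The cuspidal companion of Theorem \ref{thm1} is uniform in the second form.

\begin{thm}\label{thm2}
Let $n\geq 3$, $T\geq 1$, $|t|\leq T$ and $\pi'\in\mathcal F(T)$. Then
$$\sum_{\pi\in\mathcal F(T)}|L(1/2+it,\pi\times\tilde\pi')|^{2}\ll_{n,\eps}T^{d+\eps}.$$
\end{thm}

The closest earlier results concern two other families. Blomer \cite{Bl} obtained a second moment bound of Lindel\"of strength for $\mu_\pi$ close to $\mu_{\pi'}$, where the conductor drops. Jana \cite{Jana} and Dobrowolski, Jana and Nunes \cite{DJN} fix $\pi'$ and average over families in the conductor aspect. These are much larger: about $T^{n(n-1)}$ forms of level one have analytic conductor at most $T^n$, which for $n=3$ is $T^6$ in place of $T^5$.

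\subsection{The method}

We describe the argument for Theorem \ref{thm2} at $t=0$, suppressing $\eps$-powers. We need square-root cancellation on average in the sums $S_\pi(X)=\sum_{m\asymp X}\lambda_{\pi\times\tilde\pi'}(m)$ for $X\leq T^{n^2/2}$. Choose $\phi_\pi\in\pi$ and $\phi'\in\pi'$ whose Whittaker functions all have the \emph{same} restriction to the mirabolic subgroup, a narrow bump at $\diag(T^{n-1},\ldots,T,1)$. For $v\in\R^n$ let $J(v)$ be the mean of $\phi_\pi\overline{\phi'}$ over the unimodular lattices that contain $v$ as a primitive vector. By Rankin--Selberg theory,
$$J(Re_n)\approx S_\pi(X)/X,\qquad R^n=XT^{-n(n-1)/2}.$$
Suppose that, for all $\pi$ in some family, $J$ is essentially constant on a convex neighbourhood of $Re_n$ of volume $V\leq 1$. If $\Theta$ counts the primitive lattice vectors in this neighbourhood, then $\langle\phi_\pi,\phi'\Theta\rangle\approx VS_\pi(X)/X$. The function $\Theta$ is typically $0$ or $1$, so we expect $\|\phi'\Theta\|^2\ll V$. Bessel's inequality then gives $\sum_\pi|S_\pi(X)|^2\ll X^2/V$.

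Everything therefore depends on how fast $J$ oscillates. Let $\mathsf s_k$ be the $k$-th elementary symmetric polynomial and put
\begin{equation}\label{xi}
\xi(\mu)=\big((-2\pi)^{j-n}\,\mathsf s_{n+1-j}(\mu/iT)\big)_{1\leq j\leq n-1}.
\end{equation}
This vector is real if $\mu$ belongs to a unitary representation. It turns out that $x\mapsto J(R(x,1))$ has frequency $T(\xi(\mu_\pi)-\xi(\mu_{\pi'}))+O(T^{1/2})$. The natural families are thus convex sets in the space of characteristic polynomials, and the smallest useful ones are tubes. For a line $\ell\subset\R^{n-1}$ we define
$$\mathcal F(T,t,\ell)=\big\{\pi\in\mathcal F(T):\operatorname{dist}(\xi(\mu_\pi+it),\ell)\leq T^{-1/2}\big\},$$
where $it$ is added to each coordinate. The Jacobian of the symmetric polynomials is essentially the Plancherel density, so a tube should contain about $T^{d-(n-2)/2}=T^{n^2/2}$ forms. What we actually prove is the following.

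\begin{thm}\label{thm3}
Let $n\geq 3$, $T\geq 1$ and $|t|\leq T$.

a) If $\ell$ passes through $0$, then
$$\sum_{\pi\in\mathcal F(T,t,\ell)}|L(1/2+it,\pi)|^{2n}\ll_{n,\eps}T^{n^2/2+\eps}.$$

b) If $\pi'\in\mathcal F(T)$ and $\ell$ passes through $\xi(\mu_{\pi'})$, then
$$\sum_{\pi\in\mathcal F(T,t,\ell)}|L(1/2+it,\pi\times\tilde\pi')|^{2}\ll_{n,\eps}T^{n^2/2+\eps}.$$
\end{thm}

Every $\pi$ lies in such a tube, and keeping one term returns the convexity bounds $T^{n/4+\eps}$ and $T^{n^2/4+\eps}$.

For part a) we would like $\phi'$ to be the minimal Eisenstein series with all parameters zero. It is not square-integrable, and its normalizing zeta factors have poles on the walls $\nu_i=\nu_j$. We use wave packets whose weights vanish on the walls, and this raises two difficulties. First, such weights give access only to $n\times n$ \emph{determinants} of partial sums of $L(s,\pi)$, not to their $n$-th powers. Lemma \ref{detlemma} shows that one of these determinants is dominated by its diagonal, so nothing is lost. Secondly, the wave packet has degenerate Fourier coefficients. We show in Lemma \ref{packet} that the $k$-th one contributes $T^{-k(k-1)/2}$, which for $k=1$ is exactly what we can afford.

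Bessel's inequality has been applied to periods by Bernstein and Reznikov \cite{BR}. Its use on $\GL(n)$, with a majorant by two Eisenstein series that can be unfolded, is due to Blomer \cite{Bl}. Localized vectors in the Kirillov model, their analysis through the centre of the enveloping algebra, and mean square bounds for Eisenstein wave packets go back to Nelson \cite{Ne}. The argument gives upper bounds only, and we do not obtain asymptotic formulae.

\section{Automorphic forms on $\GL(n)$}

This section collects the Rankin--Selberg theory that we need, constructs the test vector (Lemma \ref{local}) and records a bound for lattice points (Lemma \ref{lattice}).

\subsection{Notation}

We fix $n\geq3$ and a small $\eps>0$. Implied constants may depend on both, and $T$ is large. We write $A\preccurlyeq B$ if $A\ll T^{O(\eps)}B$, where the $O$-constant depends only on $n$. The letter $c$ denotes non-zero constants that may change from line to line. A quantity is negligible if it can be made $O(T^{-B})$ for any prescribed $B$. Since $\#\mathcal F(T)\ll T^{O(1)}$ by \cite[Theorem A.1]{BTZ}, negligible terms can be summed over the family.

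Let $N\subset\GL_n$ be the upper unipotent group, $\psi$ its standard character, and $K=\mathrm O(n)$. Let $P$ be the group of matrices $p=\left(\begin{smallmatrix}h&x\\0&1\end{smallmatrix}\right)$ with $h\in\GL_{n-1}$, with the measure $\mathrm dp=\mathrm dx\dd h$. The $E_{ij}$ are the standard basis of $\mathfrak g=\mathfrak{gl}_n$, acting by right differentiation, and $D$ always denotes a monomial in a fixed basis of the Lie algebra in question. Let $G^1$ and $P^1$ consist of the real points of $\GL_n$ and $P$ with determinant $\pm1$. We regard functions on $\X=\GL_n(\Z)\backslash G^1$ as functions on $\GL_n(\A)$ that are invariant under $\GL_n(\Q)$, the centre and $\GL_n(\hat\Z)$. We put $\phi^\iota(g)=\phi({}^tg^{-1})$.

\subsection{Rankin--Selberg theory}

For functions $F$ on $\X$ and $\Phi$ on $\R^n\setminus\{0\}$, and for $g\in G^1$, put
$$J_F(e_ng)=\int_{P(\Z)\backslash P^1}F(pg)\dd p,\qquad \Theta_\Phi(g)=\sum_{v\in\Z^n\text{ primitive}}\Phi(vg).$$
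With suitably normalized measures we have, for $\kappa\in K$ and functions $\omega$ on $\R_{>0}$,
\begin{align}
\int_\X F\,\Theta_\Phi&=\int_{\R^n}J_F(v)\Phi(v)\dd v,\label{unfold}\\
\int_{P(\Q)\backslash P(\A)}F(p\kappa)\,\omega(|\det p|)\dd p&=c\int_0^\infty J_F(re_n\kappa)\,\omega(r^{-n})\frac{\mathrm dr}{r}.\label{radial}
\end{align}
For $0\leq k<n$ let $N_k$ be the unipotent radical of the standard parabolic subgroup of type $(k,1,\ldots,1)$, so that $N_0=N_1=N$. Let $\phi_k$ be the Fourier coefficient of $\phi$ along $N_k$ for the character $\psi(x_{k+1,k+2}+\ldots+x_{n-1,n})$. Thus $\phi_0$ is the Whittaker function. For $k\geq1$, the function $\phi_k$ is the $\GL_{n-k}$-Whittaker function of the constant term of type $(k,n-k)$, and it vanishes for cusp forms. Parseval's identity, applied to one column after the other, gives
\begin{equation}\label{parseval}
\int_{P(\Q)\backslash P(\A)}\phi\,\overline{\phi'}\;\omega(|\det|)=\sum_{k=0}^{n-1}\int_{\GL_k(\Q)N_k(\A)\backslash P(\A)}\phi_k\,\overline{\phi'_k}\;\omega(|\det|).
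\end{equation}

We use the following known facts. Let $\pi,\pi'$ be unitary and generic, with trivial central character and unramified at all primes. Their normalized spherical Whittaker functions satisfy \cite{JS}
\begin{equation}\label{unram}
\int_{N(\A_\fin)\backslash P(\A_\fin)}W_{\pi,\fin}\overline{W_{\pi',\fin}}\,|\det|^{s-1}=\frac{L(s,\pi\times\tilde\pi')}{\zeta(ns)}.
\end{equation}
On the Whittaker model of an irreducible generic unitary representation of $\GL_n(\R)$, the norm $\|W\|^2=\int_{N(\R)\backslash P(\R)}|W|^2$ is invariant under $\GL_n(\R)$ \cite{Ba}. Every smooth $\psi$-equivariant function on $P(\R)$ with compact support modulo $N(\R)$ is the restriction of a unique $W$ \cite{JS, Ja}. If $\pi\in\mathcal F(T)$ and $\phi\in\pi$ has Whittaker function $W\otimes W_{\pi,\fin}$, then by \cite{JS} and \cite{Li}
\begin{equation}\label{norm}
\|\phi\|^2=c\operatorname*{res}_{s=1}L(s,\pi\times\tilde\pi)\,\|W\|^2\preccurlyeq\|W\|^2,\qquad L(1+\eps,\pi\times\tilde\pi)\preccurlyeq1.
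\end{equation}
Finally, the Sobolev inequality and the rapid decay of cusp forms (see \cite[Section 2.4]{MV}) provide $j_0=j_0(n)$ such that for cuspidal $\phi$ and arbitrary smooth $\phi'$
\begin{equation}\label{sup}
\|\phi\,\overline{\phi'}\|_\infty\ll\sum_{\deg D,\,\deg D'\leq j_0}\|D\phi\|\,\|D'\phi'\|.
\end{equation}

\begin{lemma}\label{decay}
Fix $\gamma\geq0$ and $m\leq n$. There is $j$ such that every $W$ in the Whittaker model of a generic unitary representation of $\GL_m(\R)$ satisfies
$$\int|W(h)|^2|\det h|^{\gamma}\dd h\ll T^{\gamma m(m-1)/2}\sum_{\deg D\leq j}T^{-2\deg D}\|DW\|^2,$$
where $h$ runs over $\GL_{m-1}(\R)$ modulo its upper unipotent subgroup.
\end{lemma}

\begin{proof}
Write $h=a\kappa$ with $a=\diag(a_1,\ldots,a_{m-1},1)$ positive and $\kappa$ orthogonal, and put $y_i=a_i/a_{i+1}$. At the point $h$, the operator $\Ad(\kappa^{-1})E_{i,i+1}$ multiplies any Whittaker function by $2\pi iy_i$. Since $|\det h|=\prod_iy_i^i$, we obtain $|\det h|^A|W(h)|\ll\sum|DW(h)|$ for each integer $A\geq0$, with the sum over $\deg D\leq Am(m-1)/2$. We use this with $2A\geq\gamma$ where $|\det h|>T^{m(m-1)/2}$, and estimate trivially elsewhere.
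\end{proof}

\subsection{Choice of the test vector and bounds for its derivatives}

Let $a_T=\diag(T^{n-1},\ldots,T,1)$, and let $\mathfrak b\subset\mathfrak{gl}_{n-1}$ be the algebra of lower triangular matrices. For a smooth function $\theta$ supported in the unit ball of $\mathfrak b$, define a function on $P(\R)$ by
$$\varphi[\theta](xa_Tb)=\psi(x)\,\delta(a_T)^{1/2}\,T^{n(n-1)/8}\,\theta\big(T^{1/2}(b-1)\big)$$
for $x\in N(\R)$ and lower triangular $b\in\GL_{n-1}(\R)$, and by $0$ elsewhere. Here $\delta$ is the modulus character of the upper Borel subgroup of $\GL_{n-1}$, so that $\|\varphi[\theta]\|\asymp\|\theta\|_2$. We write $\varphi=\mathcal O(Z)$ if $\varphi=Z\varphi[\theta]$ and each derivative of $\theta$ is bounded independently of $T$ and of the representations involved. We fix once and for all
$$\varphi_\circ=\mathcal O(1)\quad\text{with}\quad\|\varphi_\circ\|=1.$$

\begin{lemma}\label{local}
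For $Y\in\mathfrak g$ and $\mu\in\C^n$ there is a differential operator $Y_\mu$ such that $(YW)|_P=Y_\mu(W|_P)$ for every smooth Whittaker function $W$ on $\GL_n(\R)$ with infinitesimal character $\mu$. If $Y$ is fixed, $\varphi=\mathcal O(1)$ and $Z=(1+\|\mu\|/T)^n$, then
$$Y_\mu\varphi,\ Y_\mu^*\varphi=\mathcal O(ZT),\qquad\big((E_{nj})_\mu-iT\xi_j(\mu)\big)\varphi=\mathcal O(ZT^{1/2})\quad(1\leq j<n).$$
\end{lemma}

\begin{proof}
First let $Y\in\operatorname{Lie}(P)=\mathfrak n\oplus\mathfrak b$, and decompose $\Ad(b)Y=Y_++Y_-$ accordingly. At $a_Tb$ the part $Y_+$ acts by the scalar $T\,\mathrm d\psi(Y_+)$, and $Y_-$ acts by a derivative in $b$. Each derivative in $b$ costs $T^{1/2}$, which settles this case.

For the last row we use an argument of Kostant \cite{Ko}. Let $\mathcal J\subset U(\mathfrak g)$ be the right ideal generated by the elements $Y-\mathrm d\psi(Y)$ with $Y\in\mathfrak n$. If we apply an element of $\mathcal J$ to a Whittaker function, the result vanishes at the identity. Give $E_{ij}$ the weight $i-j+1$. By the Poincar\'e--Birkhoff--Witt theorem, the graded module associated with $U(\mathfrak g)/\mathcal J$ is the ring of polynomials on the matrices $\mathsf x$ whose superdiagonal entries equal $2\pi i$ and whose higher entries vanish.

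Let $z_k$ be a central element of degree $k$ whose symbol is the sum of the principal $k\times k$ minors. It acts by a polynomial $z_k(\mu)$ with leading term $\mathsf s_k(\mu)$. On our matrices its symbol is $(-2\pi i)^{k-1}\mathsf x_{n,n+1-k}$ plus monomials of weight $k$, each of which contains a variable from the first $n-1$ rows. By induction on the weight,
\begin{equation}\label{kostant}
E_{n,n+1-k}\equiv(-2\pi i)^{1-k}z_k+\sum_\alpha z_\alpha D_\alpha\pmod{\mathcal J}\qquad(1\leq k\leq n),
\end{equation}
where the $D_\alpha$ are monomials in $\mathfrak b$ and the $z_\alpha$ are central, with $\deg z_\alpha<k$ and $\deg z_\alpha+\operatorname{wt}D_\alpha\leq k$.

Apply \eqref{kostant} to $g\mapsto W(gh)$ at $g=1$, for $h\in\GL_{n-1}(\R)$. Since $\Ad(h)$ fixes $E_{nn}$ and preserves the span of the $E_{nj}$ with $j<n$, this shows that the last row acts on $W|_P$ by differential operators. Now take $h=a_Tb$ and use $\Ad(a_T^{-1})E_{ij}=T^{i-j}E_{ij}$. At the point $a_Tb$, the operator $\Ad(b^{-1})E_{n,n+1-k}$ acts as
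$$(-2\pi iT)^{1-k}z_k(\mu)+\sum_\alpha z_\alpha(\mu)\,T^{1-k+\operatorname{wt}D_\alpha-\deg D_\alpha}\Ad(b^{-1})D_\alpha.$$
The first term is $O(ZT)$, and for $k\geq2$ it equals $iT\xi_{n+1-k}(\mu)+O(Z)$. The coefficient of $D_\alpha$ is $O(Z)$ if $D_\alpha=1$ and $O(ZT^{1-\deg D_\alpha})$ otherwise. Hence the sum over $\alpha$ and its adjoint send $\varphi$ to $\mathcal O(ZT^{1/2})$. As $\Ad(b^{-1})=1+O(T^{-1/2})$ on the support of $\varphi$, the lemma follows.
\end{proof}

\subsection{Lattice points}

\begin{lemma}\label{lattice}
Let $\Lambda\subset\R^n$ be a unimodular lattice with dual $\Lambda^*$, and let $\mathcal N$ be the number of its non-zero vectors of length at most $r$. Then
$$\mathcal N^2\ll r^n(1+r)^n\big(\lambda_1(\Lambda)^{-n}+\lambda_1(\Lambda^*)^{-n}\big).$$
\end{lemma}

\begin{proof}
Let $\lambda_1\leq\ldots\leq\lambda_n$ be the successive minima. We may assume $\mathcal N>0$. If $k$ is maximal with $\lambda_k\leq r$, then $\mathcal N\ll r^k/(\lambda_1\cdots\lambda_k)$. For $2k\leq n$ this gives $\mathcal N^2\ll(r/\lambda_1)^{2k}\leq(r/\lambda_1)^n$. For $2k>n$, Minkowski's second theorem gives $\mathcal N^2\ll r^{2k}\lambda_n^{2(n-k)}$, and we conclude with $1\ll\lambda_n\ll\lambda_1(\Lambda^*)^{-1}$.
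\end{proof}

\section{A mean value estimate}

For a smooth function $\phi'$ on $\X$ and $\kappa_0\in K$ put
$$I(\phi',\kappa_0)=\int_{P(\Q)\backslash P(\A)}|\phi'(p\kappa_0)|^2|\det p|^\eps\dd p.$$
We call $\phi'$ \emph{admissible with frequency} $\xi'\in\R^{n-1}$ if $\xi'\ll1$ and the following three conditions hold.
\begin{itemize}
\item[(A1)] On $P(\A)$ its Whittaker function has the form $\varphi_\circ\otimes W'$ for some function $W'$ on $P(\A_\fin)$.
\item[(A2)] For all fixed $D$ and $j_1,\ldots,j_a<n$ we have $\big\|D\prod_{l\leq a}(E_{nj_l}-iT\xi'_{j_l})\,\phi'\big\|\preccurlyeq T^{\deg D+a/2}$.
\item[(A3)] Uniformly in $\kappa_0\in K$ we have $I(\phi',\kappa_0)+I(\phi'^\iota,\kappa_0)\preccurlyeq1$.
\end{itemize}
We then define coefficients $\lambda_\pi^*(m)$ and $\lambda_\pi(m)$, depending on $\phi'$, by
\begin{equation}\label{coeff}
\sum_m\frac{\lambda^*_\pi(m)}{m^s}=\frac1{\zeta(ns)}\sum_m\frac{\lambda_\pi(m)}{m^s}=\int_{N(\A_\fin)\backslash P(\A_\fin)}W_{\pi,\fin}\overline{W'}\,|\det|^{s-1}.
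\end{equation}

Fix a non-zero smooth function $\omega\geq0$ supported in $[1/2,2]$, and put
$$U(y)=\frac1y\int|\varphi_\circ(h)|^2\,\omega\Big(\frac{|\det h|}{y\det a_T}\Big)\dd h,\qquad\chi(y)=\frac{\int_y^\infty x^{-1/2+2\eps}U(x)\dd x}{\int_0^\infty x^{-1/2+2\eps}U(x)\dd x}.$$
The function $U$ is supported in $[1/4,4]$, and the last denominator is $\asymp1$. Moreover $0\leq\chi\leq1$, with $\chi(y)=1$ for $y\leq1/4$ and $\chi(y)=0$ for $y\geq4$.

\begin{prop}\label{mean}
Let $\phi'$ be admissible with frequency $\xi'$, and let $\ell$ be a line through $\xi'$. If $|t|\leq T$, $|\tau-t|\leq\log T$ and $M\preccurlyeq T^{n^2/2}$, then
$$\sum_{\pi\in\mathcal F(T,t,\ell)}\Big|\sum_m\frac{\lambda_\pi(m)\chi(m/M)}{m^{1/2+2\eps+i\tau}}\Big|^2\preccurlyeq T^{n^2/2}.$$
\end{prop}

The proof occupies the rest of this section. Put $S_\pi(X)=\sum_m\lambda_\pi^*(m)m^{-i\tau}U(m/X)$, which vanishes for $X<1/4$. Up to a bounded factor, the inner sum in the proposition equals
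$$\sum_{q\geq1}q^{-in\tau}\int_0^MX^{-1/2-2\eps}S_\pi(X/q^n)\frac{\mathrm dX}X.$$
Since $\sum q^{-n/2}$ converges, Minkowski's inequality reduces the claim to
\begin{equation}\label{goal}
\sum_{\pi\in\mathcal F(T,t,\ell)}|S_\pi(X)|^2\preccurlyeq XT^{n^2/2}\qquad(1/4\leq X\leq M).
\end{equation}

\subsection{Step 1: Unfolding}

Let $\phi_\pi\in\pi$ have Whittaker function $W_\pi\otimes W_{\pi,\fin}$ with $W_\pi|_P=|\det|^{-i\tau}\varphi_\circ$. The function $W_\pi|\det|^{i\tau}$ has infinitesimal character $\mu_\pi+i\tau$ and restricts to $\varphi_\circ$, and the twist commutes with $\mathfrak{sl}_n$. By Lemma \ref{local} and \eqref{norm}, the form $\phi_\pi$ therefore satisfies (A2) with frequency $\xi=\xi(\mu_\pi+i\tau)$. In particular $\|\phi_\pi\|\preccurlyeq1$.

Put $F=\phi_\pi\overline{\phi'}$ and $R^n=X/\det a_T=XT^{-n(n-1)/2}$. We apply \eqref{radial} and \eqref{parseval} with the weight $y\mapsto\omega(R^ny)y^{i\tau}$. Only $k=0$ contributes. By \eqref{coeff}, the part of the finite adelic integral with $|\det|=1/m$ equals $\lambda^*_\pi(m)/m$. Together with (A1) this gives
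\begin{equation}\label{step1}
\int_0^\infty J_F(re_n)\,\omega(R^n/r^n)\,r^{-in\tau}\frac{\mathrm dr}r=c\,\frac{S_\pi(X)}X.
\end{equation}

\subsection{Step 2: Thickening}

Let $\mathsf g$ be the linear map of $\R^{n-1}$ that multiplies the direction of $\ell$ by $T^{-1-\eps}$ and its orthogonal complement by $T^{-1/2-\eps}$. For a large integer $A$, fix $\varrho\in C_c^\infty(\R^{n-1})$ with integral $1$ and vanishing moments of orders $1,\ldots,A$. Define
$$\Phi(r(x,1))=\varrho(x\mathsf g^{-1})\,(R/r)^n\,\omega(R^n/r^n)\,r^{-in\tau}\qquad(r>0,\ x\in\R^{n-1}),$$
and $\Phi(v)=0$ for $v_n\leq0$. This function does not depend on $\pi$. We put
$$V=R^n\det\mathsf g=XT^{-n^2/2-(n-1)\eps}\preccurlyeq1.$$

For $\pi\in\mathcal F(T,t,\ell)$, the vector $\xi-\xi'$ is $O(1)$ along $\ell$ and $O(T^{-1/2})$ across it. On the support of $\Phi$ we therefore have
$$T|x\cdot(\xi-\xi')|+T^{1/2}\|x\|\ll T^{-\eps}.$$
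Let $\partial_x=\sum_jx_jE_{nj}$. For any two functions $\phi,\phi''$ we have
$$\partial_x(\phi\overline{\phi''})=iTx\cdot(\xi-\xi')\,\phi\overline{\phi''}+\big((\partial_x-iTx\cdot\xi)\phi\big)\overline{\phi''}+\phi\,\overline{(\partial_x-iTx\cdot\xi')\phi''}.$$
Iterating this and using (A2) for both factors together with \eqref{sup}, we find $\|\partial_x^AF\|_\infty\ll T^{O(1)-A\eps}$, where the $O(1)$ does not depend on $A$. The $A$-th derivative of $u\mapsto J_F(r(ux,1))$ is $J_{\partial_x^AF}(r(ux,1))$. Up to a negligible error, $J_F(r(x,1))$ therefore equals its Taylor polynomial in $x$ of degree less than $A$. Integration against $\varrho$ retains only the constant term. From \eqref{unfold} and \eqref{step1} we conclude that
\begin{equation}\label{step2}
S_\pi(X)=\frac{cX}V\big\langle\phi_\pi,\phi'\,\overline{\Theta_\Phi}\big\rangle+(\text{negligible}).
\end{equation}

\subsection{Step 3: Bessel's inequality}

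The $\phi_\pi$ are pairwise orthogonal. By \eqref{step2}, the left hand side of \eqref{goal} is $\preccurlyeq X^2V^{-2}\|\phi'\Theta_\Phi\|^2+1$. It remains to show that
\begin{equation}\label{step3}
\|\phi'\Theta_\Phi\|^2\preccurlyeq V.
\end{equation}
The function $\Phi$ is bounded, and it is supported in an ellipsoid of volume $\asymp V$ centred at the origin. Choose $g_0\in G^1$ with $\|g_0\|\ll T^{O(1)}$ that maps this ellipsoid to a ball. Put $\Psi(v)=\|vg_0\|^{-n-n\eps}$ and $\Psi^*(v)=\|v\,{}^tg_0^{-1}\|^{-n-n\eps}$. We apply Lemma \ref{lattice} to $\Z^ngg_0$. Since the first minimum of a unimodular lattice is $O(1)$, we get
$$|\Theta_\Phi(g)|^2\preccurlyeq V\big(\Theta_\Psi(g)+\Theta_{\Psi^*}({}^tg^{-1})\big).$$
By \eqref{unfold} in polar coordinates, \eqref{radial} and (A3),
$$\int_\X|\phi'|^2\,\Theta_\Psi=c\int_KI(\phi',\kappa)\,\|e_n\kappa g_0\|^{-n-n\eps}\dd\kappa\preccurlyeq\int_K\|e_n\kappa g_0\|^{-n}\dd\kappa=1.$$
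The last equality expresses that $g_0$ preserves the volume of the unit ball. The term with $\Psi^*$ is estimated in the same way, with $\phi'^\iota$ in place of $\phi'$. This proves \eqref{step3} and Proposition \ref{mean}.

\section{The Eisenstein wave packet}

In this section we construct admissible functions from minimal Eisenstein series. The issue is (A3), which holds because the constant terms of our wave packet live far away from the cusp.

\subsection{Principal series}

Let $\nu\in\C^n$ with $\sum\nu_j=0$, and let $\rho=(\frac{n-1}2,\ldots,\frac{1-n}2)$. Let $\mathcal I(\nu)$ be the space of smooth functions on $\GL_n(\R)$ with $f(xag)=\prod_j|a_j|^{\nu_j+\rho_j}f(g)$ for $x\in N(\R)$ and diagonal $a$. By restriction to $K$ we identify all these spaces. We use the norms
$$\|f\|_j=\sum_{l\leq j}T^{-l}\|f\|_{H^l(K)}.$$
With the long Weyl element $w_0$, the Jacquet integral
$$W_{f,\nu}(g)=\int_{N(\R)}f(w_0xg)\overline{\psi(x)}\dd x$$
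converges absolutely for $\Re\nu_1>\ldots>\Re\nu_n$. It extends to an entire function of $\nu$. For $\Re\nu$ in a bounded set there is $j_1$ such that \cite{vdB}
\begin{equation}\label{moderate}
W_{f,\nu}(g)\ll\big(\|g\|(1+\|\nu\|)\big)^{j_1}\|f\|_{H^{j_1}(K)}\qquad(g\in G^1).
\end{equation}
For $\Re\nu=0$ the representation $\mathcal I(\nu)$ is unitary and irreducible, so $\|W_{f,\nu}\|$ is proportional to $\|f\|_{L^2(K)}$. Stade's formula \cite{St} for the spherical vector shows that the ratio does not depend on $\nu$. We scale the inner product on $K$ so that
\begin{equation}\label{isometry}
\|W_{f,\nu}\|=\|f\|_{L^2(K)}\qquad(\Re\nu=0).
\end{equation}

\begin{lemma}\label{sections}
There is an entire family $f_\nu\in\mathcal I(\nu)$, of polynomial growth in vertical strips, such that $W_{f_\nu,\nu}|_P=\varphi_\circ$ for $\Re\nu=0$. For fixed $j$ and fixed $\sigma=\Re\nu$ with $\sigma_1\leq\ldots\leq\sigma_n$ it satisfies
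$$\|f_\nu\|_j\ll T^{\rho\cdot\sigma+\eps}e^{\|\Im\nu\|^2/2}.$$
\end{lemma}

\begin{proof}
We define $f_\nu$ as a distribution on $K$, entire in $\nu$, by
$$\langle f_\nu,f\rangle=\int_{N(\R)\backslash P(\R)}\varphi_\circ\,\overline{W_{f,-\bar\nu}}.$$
Let $D$ be a monomial in $\operatorname{Lie}(K)$. By Lemma \ref{local}, the derivative $Df_\nu$ is given by the same formula, with $\varphi_\circ$ replaced by a function $\mathcal O((T(1+\|\nu\|)^n)^{\deg D})$. By \eqref{moderate}, all derivatives of $f_\nu$ lie in $H^{-j_1}(K)$. Hence $f_\nu$ is smooth, and $\|f_\nu\|_j$ is bounded in vertical strips by a polynomial in $T$ and $\|\nu\|$. For $\Re\nu=0$, the identity \eqref{isometry} shows that $W_{f_\nu,\nu}|_P-\varphi_\circ$ is orthogonal to every $W_{f,\nu}|_P$, so it vanishes. Lemma \ref{local} then gives $\|f_\nu\|_j\ll(1+\|\nu\|)^{nj}$ for $\Re\nu=0$.

Now put
$$\beta(\sigma)=\limsup_{T\to\infty}\frac1{\log T}\log^+\sup_{\Re\nu=\sigma}\big\|e^{\nu\cdot\nu/2}\,T^{-\rho\cdot\nu}f_\nu\big\|_j.$$
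This function is finite, and it is convex by the three lines theorem. Hence it is continuous, and we have just seen that $\beta(0)=0$. If $\sigma_1<\ldots<\sigma_n$, the integral defining $W_{f,-\bar\nu}$ converges absolutely. After the substitution $x\mapsto a_Txa_T^{-1}$ it gives
$$W_{f,-\bar\nu}(a_Tb)\ll_\sigma T^{\rho\cdot\sigma+\rho\cdot\rho}\|f\|_\infty$$
for $b$ near $1$. Using this in place of \eqref{moderate}, we find that $\beta$ is bounded on this open cone by a constant \emph{independent of} $\sigma$. By convexity, $\beta(\sigma)\leq\beta(A\sigma)/A$ for all $A\geq1$. Thus $\beta$ vanishes on the open cone, and by continuity on its closure.
\end{proof}

\subsection{The degenerate terms}

Let $E(g,f,\nu)$ be the minimal Eisenstein series on $\X$ attached to $f\in\mathcal I(\nu)$, and put $\zeta_+(\nu)=\prod_{i<j}\zeta(1+\nu_i-\nu_j)$. We use the following standard properties for $\Re\nu=0$, see \cite{CS, MW}, and \cite{La} for smooth vectors. The Whittaker function of $E(\cdot,f,\nu)$ is
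\begin{equation}\label{cs}
\zeta_+(\nu)^{-1}\,W_{f,\nu}\otimes W_{\nu,\fin},
\end{equation}
where $W_{\nu,\fin}$ is the normalized spherical Whittaker function, which is symmetric in $\nu$. We have the functional equations $E(g,f,\nu)=E(g,M(w,\nu)f,w\nu)$. The constant term along a standard parabolic subgroup $Q$ is $\sum_wE^Q(g,M(w,\nu)f,w\nu)$. Here $E^Q$ is the Eisenstein series of the Levi factor, and $w$ runs over the minimal coset representatives for its Weyl group. Finally,
\begin{equation}\label{plancherel}
\Big\|\int_{\Re\nu=0}E(\cdot,F_\nu,\nu)\dd\nu\Big\|^2\ll\int_{\Re\nu=0}\|F_\nu\|_{L^2(K)}^2\dd\nu.
\end{equation}
The same holds on $\GL_k(\Q)\backslash\GL_k(\A)$, with $\nu$ running over $(i\R)^k$.

\begin{lemma}\label{packet}
Let $H(\nu)$ be entire and symmetric. Suppose that it vanishes whenever two coordinates of $\nu$ coincide, and that $H(\nu)\preccurlyeq e^{-\|\Im\nu\|^2}$ for $\|\Re\nu\|\leq2n$. Then
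$$\phi'(g)=\int_{\Re\nu=0}H(\nu)\zeta_+(\nu)E(g,f_\nu,\nu)\dd\nu$$
is admissible with frequency $0$, and
\begin{equation}\label{eiscoeff}
\sum_m\frac{\lambda_\pi(m)}{m^s}=\int_{\Re\nu=0}\overline{H(\nu)}\prod_{j=1}^nL(s-\nu_j,\pi)\dd\nu.
\end{equation}
\end{lemma}

\begin{proof}
The product of $H$ with any subset of the factors of $\zeta_+$ is entire. By Cauchy's formula it is $\preccurlyeq e^{-\frac34\|\Im\nu\|^2}$ for $\|\Re\nu\|\leq n$. Condition (A2) follows from \eqref{plancherel}, \eqref{isometry} and Lemma \ref{local}, because $T\xi(\nu)\ll(1+\|\nu\|)^n$. In particular the integral converges in all Sobolev norms, and Fourier coefficients can be computed under the integral sign. Condition (A1) and the formula \eqref{eiscoeff} follow from \eqref{cs} and \eqref{unram}.

We turn to (A3). Write $s=1+\eps$, and decompose $I(\phi',\kappa_0)=I_0+\ldots+I_{n-1}$ according to \eqref{parseval}.

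\medskip
\textbf{1) The generic term.} We use \eqref{cs} and Minkowski's inequality in $\nu$. By \eqref{unram} the finite places contribute at most $\zeta(s)^{n^2}$. The real place is estimated by Lemma \ref{decay} with $\gamma=\eps$, applied to the translate of $W_{f_\nu,\nu}$ by $\kappa_0$. This gives $I_0\preccurlyeq1$.

\medskip
\textbf{2) The constant terms.} Let $k\geq1$ and $m=n-k$, and let $Q$ be of type $(k,m)$. Comparing Whittaker functions on $P$ in the functional equation, we obtain
$$\zeta_+(\nu)M(w,\nu)f_\nu=\zeta_+(w\nu)f_{w\nu}.$$
As $H$ is symmetric, all $w$ contribute equally, and the constant term of $\phi'$ along $Q$ equals
\begin{equation}\label{constant}
\binom nk\int_{\Re\nu=0}H(\nu)\zeta_+(\nu)E^Q(g,f_\nu,\nu)\dd\nu.
\end{equation}
We parametrize the domain of $I_k$ by $p=\diag(g_1,g_2,1)\kappa$. Here $g_1\in\GL_k(\Q)\backslash\GL_k(\A)$, the element $g_2$ runs over $\GL_{m-1}(\A)$ modulo its upper unipotent subgroup, and $\kappa\in\mathrm O(n-1)$. The measure is $|\det g_1|^{1-m}|\det g_2|^k\dd g_1\dd g_2\dd\kappa$, and the modulus character of $Q$ is $\delta_Q=|\det g_1|^m|\det g_2|^{-k}$. With $\eta=|\det g_1||\det g_2|^{-k/m}$ we obtain
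\begin{equation}\label{Ik}
I_k=c\iiint\big|\eta^{s/2}\,\delta_Q^{-1/2}\,\phi'_k(p\kappa_0)\big|^2\,|\det g_2|^{sn/m-1}\dd g_1\dd g_2\dd\kappa.
\end{equation}

\medskip
\textbf{3) Shifting the contour.} Write $\nu=(\nu',\nu'')+z\varpi$. Here $\nu'\in(i\R)^k$ and $\nu''\in(i\R)^m$ have coordinate sum zero, and $\varpi$ has $k$ entries $1$ followed by $m$ entries $-k/m$. For $\kappa_1\in\mathrm O(k)$, let $W_{\nu,\kappa_1,\kappa}$ be the Jacquet integral on $\GL_m(\R)$, with parameter $\nu''$, of the function $\kappa_2\mapsto f_\nu(\diag(\kappa_1,\kappa_2)\kappa\kappa_0)$ on $\mathrm O(m)$. By \eqref{constant}, and \eqref{cs} for $\GL_m$,
$$\delta_Q^{-1/2}\phi'_k(p\kappa_0)=c\int H(\nu)\frac{\zeta_+(\nu)}{\zeta_+(\nu'')}\,\eta^z\,E\big(g_1,\ \kappa_1\mapsto W_{\nu,\kappa_1,\kappa}(g_{2,\infty}),\ \nu'\big)\,W_{\nu'',\fin}(g_{2,\fin})\dd\nu,$$
where $E$ is now the Eisenstein series on $\GL_k$. The integrand is entire in $z$, and we move $z$ to the line $\Re z=-s/2$. This cancels the factor $\eta^{s/2}$ in \eqref{Ik}. The new real part $\sigma=-\frac s2\varpi$ is non-decreasing and has norm at most $n$. Since $\rho\cdot\varpi=kn/2$, Lemma \ref{sections} gives
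\begin{equation}\label{fnu}
\|f_\nu\|_j^2\preccurlyeq T^{-kn/2}e^{\|\Im\nu\|^2}.
\end{equation}
We apply the Cauchy--Schwarz inequality in $\nu''$, and \eqref{plancherel} on $\GL_k$ in the variables $(\nu',z)$. By \eqref{unram}, the finite part of the $g_2$-integral is at most $\zeta(sn/m)^{m^2}$. It follows that
$$I_k\preccurlyeq\int_{\Re\nu=\sigma}e^{-\frac54\|\Im\nu\|^2}\iiint|W_{\nu,\kappa_1,\kappa}(h)|^2\,|\det h|^{sn/m-1}\dd h\dd\kappa_1\dd\kappa\dd\nu.$$

\medskip
\textbf{4) Restriction to a submanifold.} We use Lemma \ref{decay} with $\gamma=sn/m-1=k/m+O(\eps)$, and \eqref{isometry} for $\GL_m$. For some $j$, the inner triple integral is then
$$\preccurlyeq T^{k(m-1)/2}(1+\|\nu\|)^{2j}\sum_{\deg D\leq j}T^{-2\deg D}\int_{\mathcal Y\kappa_0}|Df_\nu|^2,\qquad\mathcal Y=(\mathrm O(k)\times\mathrm O(m))\,\mathrm O(n-1),$$
where $D$ runs over monomials in $\operatorname{Lie}(K)$. The set $\mathcal Y$ is an orbit of a compact group and carries its invariant measure. It consists of the matrices in $K$ whose last column begins with $k$ zeros, so it has codimension $k$. The Sobolev inequality at scale $1/T$ in the $k$ normal directions gives $\int_{\mathcal Y\kappa_0}|f|^2\ll T^k\|f\|_k^2$. With \eqref{fnu} we arrive at
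$$I_k\preccurlyeq T^{k(m-1)/2+k-kn/2}=T^{-k(k-1)/2}\leq1.$$

\medskip
\textbf{5) The dual function.} The function $\phi'^\iota$ is the wave packet with weight $H(-\nu)$ and sections $g\mapsto f_{-w_0\nu}(w_0\,{}^tg^{-1})$. The involution permutes the standard parabolic subgroups, so the constant terms of $\phi'^\iota$ again have the shape \eqref{constant}. The map $\nu\mapsto-w_0\nu$ preserves $\rho$, $\zeta_+$ and the cone $\sigma_1\leq\ldots\leq\sigma_n$, so the new sections obey the bounds of Lemma \ref{sections}. The estimates for the $I_k$ used only these two properties. Hence $I(\phi'^\iota,\kappa_0)\preccurlyeq1$ as well.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

\subsection{The cuspidal case}

We begin with part b). Let $\phi'\in\pi'$ be the form whose archimedean Whittaker function restricts to $\varphi_\circ$. It is admissible with frequency $\xi(\mu_{\pi'})$. Indeed, (A1) holds by construction, and (A2) follows from Lemma \ref{local} and \eqref{norm}. In (A3) only the term $k=0$ of \eqref{parseval} is present, and it is bounded by \eqref{unram}, \eqref{norm} and Lemma \ref{decay}. This also applies to $\phi'^\iota\in\tilde\pi'$, since by \eqref{norm} the involution preserves the norms of Whittaker functions. The $\lambda_\pi(m)$ are the coefficients of $L(s,\pi\times\tilde\pi')$.

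The term $\pi=\pi'$ is acceptable by the convexity bound \cite{Li}. For $\pi\neq\pi'$ the function $L(z)=L(1/2+it+z,\pi\times\tilde\pi')$ is entire and satisfies
$$L(-z)=\gamma(z)\overline{L(\bar z)},\qquad\gamma(z)=\epsilon\prod_{j=1}^{n^2}\frac{\Gamma_\R(1/2+z+\bar\alpha_j)}{\Gamma_\R(1/2-z+\alpha_j)},$$
with $|\epsilon|=1$, $\Re\alpha_j>-1$ and $\alpha_j\ll T$. As we do not assume temperedness, $\gamma$ may have up to $n^2$ poles $z_0$ with $\Re z_0\geq\eps$. Let $G(z)=e^{z^2}\prod(1-z/z_0)$, with the product over these poles, and let $X_0=T^{n^2/2}$. By the residue theorem,
$$L(0)=\int_{(2)}\Big(G(-z)X_0^zL(z)+G(z)\gamma(z)X_0^{-z}\overline{L(\bar z)}\Big)\frac{\mathrm dz}{2\pi iz}.$$
By Stirling's formula, the factors in front of $L(z)$ and $\overline{L(\bar z)}$ are $\ll X_0^{\Re z}e^{-|\Im z|^2/2}$ in every fixed strip $2\eps\leq\Re z\leq A$. We split both Dirichlet series with the cutoff $\chi(m/M)$, where $M=X_0T^\eps$. The parts with $1-\chi$ are negligible, as a shift to the right shows. In the other parts we move to $\Re z=2\eps$ and discard $|\Im z|>\log T$. The Cauchy--Schwarz inequality and Proposition \ref{mean} now give part b).

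\subsection{Interlude: from powers to determinants}

From now on let $L(z)=L(1/2+it+z,\pi)$ and $\Delta=\eps\log T$. For $a\in\R$ and $\mathbf a\in\R^n$ put
$$\mathcal S_\pi(a)=\int_{(0)}L(z)e^{z^2+az}\frac{\mathrm dz}{2\pi i},\qquad\mathcal D_\pi(\mathbf a)=\det\big(\mathcal S_\pi(a_i-j\Delta)\big)_{1\leq i,j\leq n}.$$
Thus $\mathcal S_\pi(a)$ is a smooth partial sum of $L(1/2+it,\pi)$ over $m\approx e^a$. The convexity bound gives $\mathcal S_\pi(a)\ll T^n$. Let $\mathcal A$ be the set of $\mathbf a\in\R^n$ such that for all $i,j$
$$|a_i-a_j|\leq2n\Delta,\qquad-2n\log T\leq a_i\leq\frac n2\log T+2n\Delta.$$

\begin{lemma}\label{detlemma}
For $\pi\in\mathcal F(T)$ and $|t|\leq T$ we have, up to a negligible error,
$$|L(1/2+it,\pi)|^n\preccurlyeq\int_{\mathcal A}|\mathcal D_\pi(\mathbf a)|\dd\mathbf a.$$
\end{lemma}

\begin{proof}
The gamma factor of $L(z)$ is $\prod_{j\leq n}\Gamma_\R(z+\alpha_j)$, where $\alpha_j\ll T$ and $\Re\alpha_j\geq1/(n^2+1)$ by \cite{MS}. Given $B$, let $A$ be an integer that is large in terms of $B$ and $1/\eps$, and put
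$$\gamma(z)=\prod_{j=1}^n\frac{\Gamma_\R(z+\alpha_j)}{\Gamma_\R(\alpha_j)}\prod_{l=0}^A\frac{(\alpha_j+2l+z)(\bar\alpha_j+2l-z)}{|\alpha_j+2l|^2},\qquad v_\pi=\frac12\sum_{j=1}^n\log(1+|\alpha_j|).$$
Then $0\leq v_\pi\leq\frac n2\log T+O(1)$. In the strip $|\Re z|\leq A$ the function $\gamma$ is holomorphic, and Stirling's formula gives $\gamma(z)\ll\exp(v_\pi\Re z+O(|z|))$. Define
$$F(u)=\int_{(0)}\gamma(z)L(z)e^{2z^2+uz}\frac{\mathrm dz}{2\pi i},\qquad g(v)=\int_{(0)}\gamma(z)e^{z^2-vz}\frac{\mathrm dz}{2\pi i}.$$
Fourier inversion and contour shifts give
\begin{equation}\label{conv}
L(0)=\int_\R F(u)\dd u,\qquad F(u)=\int_\R g(a-u)\mathcal S_\pi(a)\dd a,\qquad g(v)\ll e^{-A|v-v_\pi|}.
\end{equation}
By the functional equation, $\gamma(z)L(z)$ is a constant multiple of a real function on the imaginary axis. Hence $|F(-u)|=|F(u)|$, and a shift to $\Re z=A$ gives $F(u)\ll(T^{n/2}e^{-|u|})^A$. Let $\mathfrak m$ be the maximum of $|F(u)|$ for $|u|\leq2n\log T$. Up to a negligible error $L(0)\ll\mathfrak m\log T$, so we may assume $\mathfrak m\geq T^{-B}$.

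Let $u_0$ maximize
$$|F(u)|\exp(Cu^2/\Delta^2),\qquad C=\tfrac12\log(2\cdot n!),$$
on $|u|\leq2n\log T$. By symmetry we can take $u_0\leq0$. The exponential is bounded in terms of $n$ and $\eps$, so $|F(u_0)|\gg\mathfrak m$. The decay of $F$ then forces $|u_0|\leq n\log T$, and all points $u_0+(i-j)\Delta$ lie in the range of maximization. For a permutation $w\neq1$ we have $\sum_i(i-w(i))=0$, and therefore
$$\prod_{i=1}^n\big|F(u_0+(i-w(i))\Delta)\big|\leq|F(u_0)|^n\exp\Big(-C\sum_i(i-w(i))^2\Big)\leq\frac{|F(u_0)|^n}{2\cdot n!}.$$
In the determinant below, the identity permutation thus outweighs all others together. By \eqref{conv} and linearity in the rows,
$$\frac12|F(u_0)|^n\leq\big|\det\big(F(u_0+(i-j)\Delta)\big)\big|=\Big|\int_{\R^n}\prod_{i=1}^ng(a_i-u_0-i\Delta)\,\mathcal D_\pi(\mathbf a)\dd\mathbf a\Big|.$$
The region where $|a_i-u_0-i\Delta-v_\pi|>\Delta$ for some $i$ contributes $O(T^{n^2-A\eps})$, which is negligible. Its complement lies in $\mathcal A$, and $g$ is bounded.
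\end{proof}

\subsection{Endgame: the standard $L$-function}

The set $\mathcal A$ does not depend on $\pi$ and has volume $\preccurlyeq1$. By Lemma \ref{detlemma} and the Cauchy--Schwarz inequality, part a) follows from
\begin{equation}\label{last}
\sum_{\pi\in\mathcal F(T,t,\ell)}|\mathcal D_\pi(\mathbf a)|^2\preccurlyeq T^{n^2/2}\qquad(\mathbf a\in\mathcal A).
\end{equation}
To prove this we write
$$\mathcal D_\pi(\mathbf a)=\int\det\big(e^{-j\Delta z_i}\big)\prod_{i=1}^nL(z_i)\,e^{z_i^2+a_iz_i}\frac{\mathrm d\mathbf z}{(2\pi i)^n}$$
and substitute $z_i=z+\nu_i$ with $\sum\nu_i=0$. Let $H$ be the symmetrization of
$$\nu\mapsto e^{\nu\cdot\nu+\mathbf a\cdot\nu}\det\big(e^{-j\Delta\nu_i}\big).$$
Thanks to the determinant, $H$ vanishes whenever two coordinates coincide. The $a_i$ differ by $O(\eps\log T)$ and $\sum\nu_i=0$, so $H$ also satisfies the bound required in Lemma \ref{packet}. Let $\phi'$ be the corresponding wave packet. It is admissible with frequency $0$ and does not depend on $\pi$. For $\Re\nu=0$ we have $\overline{H(\nu)}=H(-\nu)$, so that \eqref{eiscoeff} gives
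$$\mathcal D_\pi(\mathbf a)=c\int_{(2)}X_0^z\,e^{nz^2}\sum_m\frac{\lambda_\pi(m)}{m^{1/2+it+z}}\dd z,\qquad\log X_0=\sum_ia_i-\frac{n(n+1)}2\Delta.$$
By the definition of $\mathcal A$ we have $X_0\preccurlyeq T^{n^2/2}$. As in the cuspidal case, we insert $\chi(m/M)$ with $M=(1+X_0)T^\eps$, move to $\Re z=2\eps$ and discard $|\Im z|>\log T$, all at a negligible cost. Proposition \ref{mean} yields \eqref{last}, and the proof of Theorem \ref{thm3} is complete.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Let $\xi'=0$ for Theorem \ref{thm1} and $\xi'=\xi(\mu_{\pi'})$ for Theorem \ref{thm2}. For $\pi\in\mathcal F(T)$ and $|t|\leq T$, the points $\xi(\mu_\pi+it)\in\R^{n-1}$ lie at bounded distance from $\xi'$. Choose $O(T^{(n-2)/2})$ lines $\ell$ through $\xi'$ whose directions form a net in the unit sphere, with mesh a sufficiently small multiple of $T^{-1/2}$. The families $\mathcal F(T,t,\ell)$ then cover $\mathcal F(T)$. Since
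$$\frac{n^2}2+\frac{n-2}2=d,$$
both theorems follow on summing the bounds of Theorem \ref{thm3} over these lines.

\end{document}
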